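\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\mA}{\mathbb A}
\newcommand{\mC}{\mathbb C}
\newcommand{\mF}{\mathbb F}
\newcommand{\mK}{\mathbb K}
\newcommand{\mO}{\mathbb O}
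\newcommand{\mg}{\mathfrak g}
\newcommand{\mh}{\mathfrak h}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\Fin}{\mathcal Fin}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Finite $W$-algebras and Soergel bimodules]{Finite $W$-algebras, Soergel bimodules and dual Springer fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the abelian category of finite dimensional modules over an arbitrary finite $W$-algebra, at every central character, by a graded algebra constructed from Soergel bimodules. A regular block depends only on the integral Weyl group, a two-sided cell and a module category over Lusztig's asymptotic category. For every special nilpotent orbit we prove that the endomorphism algebra of a minimal projective generator of the polynomial modules is the Ext algebra of the finite dimensional simple modules attached to the Langlands dual orbit. In type $\rm D$ we obtain a conjecture of Ehrig and Stroppel on Khovanov arc algebras.
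\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Ehrig and Stroppel \cite{ES1} study an algebra $\mK_k$ whose underlying space is the cohomology of all pairwise intersections of components of the type $\rm D$ Springer fibre of Jordan type $(k,k)$. They conjecture that it controls the polynomial representations of the finite $W$-algebra of a different nilpotent element, of Jordan type $2^k$. This is a test case for a problem which they raise in general: to describe the abelian category of finite dimensional modules over a finite $W$-algebra. We give such a description in terms of Soergel bimodules. We also show that the appearance of a second nilpotent element is an instance of Langlands duality, valid for all special orbits.

Let $\mg$ be a complex reductive Lie algebra with Cartan subalgebra $\mh$. Let $e\in\mg$ be nilpotent, with finite $W$-algebra $\cW=\cW(\mg,e)$, \cite{Pr}. The centre of $\cW$ is that of $U(\mg)$. For $\la\in\mh^*$ let $\Fin_\la(e)$ be the category of finite dimensional $\cW$-modules with generalized central character $\la$, normalized so that $\rho$ is the trivial character.

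The simple objects were classified by Losev \cite{Lo1} up to the action of the component group, and by Losev and Ostrik \cite{LO} for integral $\la$; see \cite{DF} for the Grothendieck group at regular $\la$. Much less is known about extensions. Brundan and Kleshchev \cite{BK} described the polynomial modules in type $\rm A$. Petukhov \cite{Pe} and Liu and Li \cite{LL} treated minimal orbits. If $e$ is regular in a Levi subalgebra, one can use singular blocks of category $\cO$, \cite{We}.

Suppose that $\la$ is regular, with integral Weyl group $W_\la$. The theory of primitive ideals attaches a nilpotent orbit to each two-sided cell $\cJ$ of $W_\la$. Lusztig attaches to $\cJ$ a multifusion category $\cA_\cJ$ whose simple objects are the Soergel bimodules $B_x$, $x\in\cJ$, over the ring $R=\mC[\mh^*]$. In Definition~\ref{defR} we turn
\[
\cR_\cJ=\bigoplus_{x\in\cJ}\Hom^\bullet(B_x,R)\otimes B_x
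\]
into a graded algebra in $\cA_\cJ$. Here morphisms are taken modulo those which factor through higher cells. Only the reflection group $W_\la$ and the cell enter the definition.

\begin{introthm}\label{thmA}
Let $\la$ be regular. Then $\Fin_\la(e)=\bigoplus_\cJ\Fin_\cJ$, where $\cJ$ runs through the cells of $W_\la$ attached to the orbit of $e$. The semisimple objects of $\Fin_\cJ$ form a module category $\cM_\cJ$ over $\cA_\cJ$, and
\[
\Fin_\cJ\;\simeq\;\{\text{nilpotent $\cR_\cJ$-modules in }\cM_\cJ\}.
\]
\end{introthm}

For integral $\la$ the module category is known from \cite{LO}, so the block is completely determined. Singular central characters are described in Corollary~\ref{singular}. Theorem~\ref{thmA} also relates $W$-algebras of different Lie algebras, in the way that Soergel's theory relates their categories $\cO$. Recall that three cells, one in type ${\rm E}_7$ and two in type ${\rm E}_8$, are called exceptional.

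\begin{introthm}\label{thmB}
Let $\mg$ be simple, and let $\la$ and $\cJ$ be as in Theorem~\ref{thmA}. Let $\mg'$ be any reductive Lie algebra whose Weyl group, as a Coxeter group acting on a Cartan subalgebra, is identified with $W_\la$ acting on $\mh$. Let $e'\in\mg'$ be a special nilpotent element attached to $\cJ$, with Lusztig's finite group $\Gamma$.

If $\Gamma$ is trivial or $\cJ$ is exceptional, then $\Fin_\cJ$ is a finite direct sum of copies of $\Fin_\rho(e')$. Otherwise $\Gamma$ acts on $\Fin_\rho(e')$, and $\Fin_\cJ$ is a finite direct sum of categories of $\psi$-twisted $H$-equivariant objects of $\Fin_\rho(e')$, for subgroups $H\subset\Gamma$ and classes $\psi\in H^2(H,\mC^*)$.
\end{introthm}

We do not determine the pairs $(H,\psi)$ which occur for non-integral $\la$.

Call a module \emph{polynomial} if it can be obtained from simple modules by projective functors, finite direct sums and subquotients. The polynomial modules form a category $\Fin^\pol_\rho(e)$ with enough projectives. Let $\check\mg$ be the Langlands dual Lie algebra. For special $e$ let $\check e\in\check\mg$ lie in the Spaltenstein dual orbit, and let $\check\cW_\rho$ be the quotient of $\cW(\check\mg,\check e)$ at the trivial central character.

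\begin{introthm}\label{thmC}
Let $\mg$ be simple and $e$ special. Let $P$ be a minimal projective generator of $\Fin_\rho^\pol(e)$, and let $\check L$ be the direct sum of the finite dimensional simple $\check\cW_\rho$-modules. There is an isomorphism of graded algebras
\[
\End_{\cW(\mg,e)}(P)\;\cong\;\Ext^\bullet_{\check\cW_\rho}(\check L,\check L).
\]
\end{introthm}

The summands of $\check L$ localize to sheaves supported on the Springer fibre of $\check e$. The right hand side thus plays the role of the convolution algebra of \cite{ES1}, whether or not the components are smooth. For $\check e$ regular in a Levi subalgebra, the theorem is close to the parabolic-singular duality of \cite{BGS} and to symplectic duality \cite{BLPW}. It also covers distinguished elements, where the Slodowy slice has no Hamiltonian torus action and these dualities are not available.

Finally, the arc algebra is a product $\mK_k^{\rm even}\times\mK_k^{\rm odd}$ of two isomorphic factors.

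\begin{introthm}\label{thmD}
Let $e$ be a Richardson element for a parabolic subalgebra $\mathfrak p$, with trivial component group in the adjoint group. Then $\Fin^\pol_\rho(e)$ is a quotient of $\cO_0^{\mathfrak p}$, by a functor which is fully faithful on projectives.

Let $\mg=\mathfrak{so}_{2k}$ with $k\geq4$, and let $e$ have Jordan type $2^k$ for even $k$ and $(2^{k-1},1^2)$ for odd $k$. Then $\End_\cW(P)\cong\mK_k^{\rm even}$.
\end{introthm}

The first part is the generalization anticipated in \cite{ES1}. For even $k$, the product over the two orbits of type $2^k$, which fuse under the group $O(2k)$ used there, gives \cite[Conjecture E]{ES1}. That paper does not spell out a definition of polynomial modules, and we use the one above.

The proof of Theorem~\ref{thmA} represents Losev's restriction functor by a coalgebra in Soergel bimodules, and shows that this coalgebra can be made homogeneous. The idea of lifting coalgebras from $\cA_\cJ$ to Soergel bimodules is due to Mackaay, Mazorchuk, Miemietz, Tubbenhauer and Zhang \cite{MMMTZ}, who used it to classify simple transitive $2$-representations. Lemma~\ref{frob} is a version of their separable Frobenius structure on Duflo involutions, and their classification suggested Theorem~\ref{thmC}. The $2$-representation on all of $\Fin_\cJ$ is in general neither finitary nor simple.

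\subsection*{Outline}
Section~\ref{S2} contains the results on Soergel bimodules. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{S3}. Section~\ref{S4} treats polynomial modules, and Section~\ref{S5} proves the duality. Section~\ref{S6} returns to category $\cO$ and arc algebras.

\section{Soergel bimodules and the asymptotic category}\label{S2}

\subsubsection*{Conventions}
The ground field is $\mC$. Let $W$ be a Weyl group, acting on the sum of its reflection representation and a trivial one. Let $R$ be the ring of polynomial functions on this space, with linear forms in degree $2$, and let $\cH$ be the category of Soergel bimodules. We write $XY$ for $X\otimes_RY$, $\one$ for $R$, and $\Hom^\bullet=\bigoplus_i\Hom^i$ for graded morphism spaces.

The indecomposable bimodules $B_x$ categorify the Kazhdan--Lusztig basis $b_x$, with structure constants $h_{x,y,z}\in\mathbb N[v,v^{-1}]$. The left and right dual of $B_x$ is $B_{x^{-1}}$. The space $\Hom^i(B_x,B_y)$ vanishes for $i<0$ and has dimension $\delta_{x,y}$ for $i=0$. The identity is minimal in the two-sided order. We freely use the properties P1--P15 of cells, \cite[Chapters 14, 15]{Lu2}.

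\subsection{The asymptotic category}
Fix a two-sided cell $\cJ$ with $\mathbf a$-value $a$. Let $\cH_\cJ$ be the quotient of $\cH$ by all morphisms which factor through sums of bimodules $B_z$ with $z\not\leq\cJ$. From now on we work in $\cH_\cJ$.

\begin{remark}\label{whichideal}
For $x\in\cJ$ and $z\not\leq\cJ$, a morphism $B_x\to B_z$ factors through $B_xB_{x^{-1}}B_z$, whose summands lie strictly above $\cJ$. So the functor $\Hom^\bullet(B_x,-)$ is unchanged if we kill fewer of the $B_z$, provided that we kill all those with $z>\cJ$.
\end{remark}

Let $\cA=\cA_\cJ$ be the semisimple category of finite direct sums of the $B_x$, $x\in\cJ$, with morphisms of degree $0$. For $X,Y\in\cA$ there is a decomposition
\begin{equation}\label{dec}
XY\cong\bigoplus_{j=-a}^aZ_j,\qquad Z_j\in\cA,
\end{equation}
in which the inclusion of $Z_j$ has degree $j$ and the projection has degree $-j$. Put $X\bullet Y=Z_{-a}$, with inclusion $\iota=\iota_{X,Y}$. A morphism from an object of $\cA$ to $XY$ vanishes if its degree is less than $-a$, and factors uniquely through $\iota$ if its degree is $-a$. The projection $\pi:XY\to Z_a$ has the dual property. The associator of $\bullet$ is determined by $(\iota\otimes1)\iota=(1\otimes\iota)\iota$, and we suppress it.

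Let $D=\bigoplus_dB_d$, where $d$ runs through the Duflo involutions in $\cJ$. Morphisms from objects of $\cA$ to $\one$ have degree at least $a$. Those of degree $a$ factor uniquely through a fixed morphism $\epsilon:D\to\one$. The category $(\cA,\bullet)$ is multifusion with unit $D$, and its Grothendieck ring is Lusztig's asymptotic ring, with basis $t_x=[B_x]$; see \cite[Chapter 18]{Lu2}, \cite{EW}.

We use $(\epsilon\otimes1)\iota:D\bullet X\to X$ and its mirror image as unit constraints. To see that this map is invertible, note that the evaluation $XX^\vee\to\one$ factors through $\epsilon$ for degree reasons. By the zigzag identity the map is then a split epimorphism, and its source is isomorphic to its target.

\begin{definition}\label{defR}
Let $\cR_i\in\cA$ represent the functor $X\mapsto\Hom^{a+i}(X,\one)$. The operation $(f,g)\mapsto(f\otimes g)\iota$ defines associative products $\cR_i\bullet\cR_j\to\cR_{i+j}$. We obtain a graded algebra $\cR_\cJ=\bigoplus_{i\geq0}\cR_i$ with $\cR_0=D$. A module over it is \emph{nilpotent} if $\cR_i$ acts by zero for large $i$.
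\end{definition}

\subsection{Retractions}

\begin{lemma}\label{frob}
There are natural morphisms $p=p_{X,Y}:XY\to X\bullet Y$ of degree $a$ with $p\iota=1$ and
\[
(1\otimes p_{Y,Z})(\iota_{X,Y}\otimes1)=\iota p,\qquad (p_{X,Y}\otimes1)(1\otimes\iota_{Y,Z})=\iota p.
\]
\end{lemma}

\begin{proof}
Let $\eta:XY\to XY$ be multiplication by a fixed strictly dominant linear form between the two factors. By the relative hard Lefschetz theorem \cite{EW}, the map $\ell=\pi\eta^a\iota:Z_{-a}\to Z_a$ is invertible. Put $p=\ell^{-1}\pi\eta^a$.

Multiplication between $Y$ and $Z$ commutes with $\iota_{X,Y}\otimes1$. Hence $(1\otimes p)(\iota\otimes1)=u\eta^a$, where
\[
u=(1\otimes\ell^{-1}\pi)(\iota\otimes1):(X\bullet Y)Z\longrightarrow X(Y\bullet Z)
\]
has degree $-2a$. In terms of \eqref{dec}, only the component of $u$ from the highest summand of the source to the lowest summand of the target can be nonzero. Thus $u\eta^a=\iota\phi p$ for a morphism $\phi$ in $\cA$. Precomposing with $\iota$ and using $(\iota\otimes1)\iota=(1\otimes\iota)\iota$ gives $\iota=\iota\phi$, so $\phi=1$. The second identity is the mirror image of the first.
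\end{proof}

\begin{lemma}\label{radical}
The endomorphism $1-\iota p$ of $XY$ factors through $1_X\otimes r$, for a morphism $r:DY\to Y$ which restricts to zero or to a morphism of positive degree on each summand in \eqref{dec}.
\end{lemma}

\begin{proof}
The morphism $r=\epsilon\otimes1-p_{D,Y}$ has degree $a$ and vanishes on the lowest summand, so it has the required form. We have $(1\otimes\epsilon\otimes1)(\iota_{X,D}\otimes1)=1$, and $(1\otimes p_{D,Y})(\iota_{X,D}\otimes1)=\iota p$ by Lemma~\ref{frob}. Subtract these two equations.
\end{proof}

\subsection{Rigidity of coalgebras}
A hat on a graded category means that $\bigoplus_i\Hom^i$ is replaced by $\prod_i\Hom^i$. Let $(C,\Delta)$ be a counital coalgebra in $\widehat\cH_\cJ$ with $C\in\cA$. Write $\Delta=\sum_{k\geq0}\Delta_k$ with $\Delta_k$ of degree $k-a$. Then $\Delta_0=\iota\delta$, and the degree $a$ component of the counit is $\epsilon\xi$, for unique morphisms $\delta:C\to C\bullet C$ and $\xi:C\to D$ in $\cA$. The lowest terms of the coalgebra axioms say that $(C,\delta,\xi)$ is a coalgebra in $\cA$.

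\begin{prop}\label{rigid}
Suppose that $\delta$ has a retraction $s$ as a morphism of $(C,\delta)$-bicomodules in $\cA$. Then there is an automorphism $u$ of $C$, equal to $1$ in degree zero, with $(u\otimes u)\Delta u^{-1}=\Delta_0$.
\end{prop}

\begin{proof}
This is the usual argument for rigidity of separable algebras. Put $r=sp:CC\to C$. Then $r\Delta_0=1$, and Lemma~\ref{frob} with the naturality of $\iota$ and $p$ gives
\[
(1\otimes r)(\Delta_0\otimes1)=\Delta_0r=(r\otimes1)(1\otimes\Delta_0).
\]
So $\gamma=\epsilon\xi r:CC\to\one$ satisfies $\gamma\Delta_0=\epsilon\xi$ and
\[
(1\otimes\gamma)(\Delta_0\otimes1)=r=(\gamma\otimes1)(1\otimes\Delta_0).
\]
Suppose that $\Delta_j=0$ for $0<j<k$. Coassociativity gives
\[
(\Delta_0\otimes1)\Delta_k+(\Delta_k\otimes1)\Delta_0=(1\otimes\Delta_0)\Delta_k+(1\otimes\Delta_k)\Delta_0.
\]
Put $g=(\gamma\otimes1)(1\otimes\Delta_k)\Delta_0$, an endomorphism of $C$ of degree $k$. Apply the operation $\phi\mapsto(\gamma\otimes1\otimes1)(1\otimes\phi)\Delta_0$ to the four terms. They become, in the same order,
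\[
(1\otimes g)\Delta_0+(g\otimes1)\Delta_0=\Delta_0g+\Delta_k.
\]
Conjugation by $1-g$ therefore removes $\Delta_k$ and changes no lower term. The product of these automorphisms for $k=1,2,\ldots$ converges.
\end{proof}

\section{Finite dimensional modules}\label{S3}

\subsection{Harish-Chandra bimodules}
Let $U=U(\mg)$, let $\mO$ be the orbit of $e$, and let $Q$ be the reductive centralizer of $e$. Let $\la$ be regular and dominant. Denote by $\HC$ the category of Harish-Chandra bimodules for the adjoint group with generalized central character $\la$ on both sides. We use two known results.

\smallskip\noindent
(S) \emph{The projective pro-objects of finite type in $\HC$, that is, the projective functors, form a monoidal category equivalent to $\widehat\cH$ for the group $W_\la$ acting on $\mh^*$.} This is Soergel's theorem \cite{So}; see \cite{Vu} for non-integral $\la$. The object $B_x$ is the projective cover of a simple bimodule $\mathsf L_x$. The associated variety of $\mathsf L_x$ is the closure of a nilpotent orbit. It depends only on the cell of $x$ and increases strictly along the two-sided order, \cite{Ja}.

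\smallskip\noindent
(L) \emph{There is an exact monoidal functor $V\mapsto V_\dagger$ from Harish-Chandra bimodules supported on $\overline\mO$ to finite dimensional $Q$-equivariant $\cW$-bimodules. Its kernel consists of the bimodules supported on $\overline\mO\setminus\mO$. It identifies the quotient category with a full subcategory closed under subquotients. Every quotient of $\cW$ by a $Q$-stable ideal of finite codimension has the form $(U/I)_\dagger$.} See \cite[Theorems 1.2.2 and 1.3.1]{Lo1}.

\smallskip
The radical of an equivariant bimodule is $Q$-stable. Since $Q$ is reductive, an equivariant bimodule is semisimple if and only if its underlying bimodule is. So (L) implies that $\dagger$ takes heads in the quotient category to heads of bimodules.

The identity component of $Q$ preserves all ideals of $\cW$. Hence every $N\in\Fin_\la(e)$ is a module over some $(U/I)_\dagger$, where $U/I\in\HC$ is supported on $\overline\mO$. Let $\widehat\cW=\varprojlim(U/I)_\dagger$, the limit being over all such $I$. Then $\Fin_\la(e)$ is the category of finite dimensional discrete $\widehat\cW$-modules.

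The rule $X\cdot N=(X/XI)_\dagger\otimes_\cW N$ defines an action of $\widehat\cH$ on $\Fin_\la(e)$. As $\widehat\cH$ is rigid, $X$ acts by an exact functor, left and right adjoint to $X^\vee$. This functor is given by tensoring with the bimodule
\[
F(X)=\varprojlim\,(X/XI)_\dagger .
\]
So $F(X)$ is finitely generated and projective on both sides, $F(\one)=\widehat\cW$, and $F(X)\otimes_{\widehat\cW}F(Y)=F(XY)$.

\subsection{The coalgebra of a $W$-algebra}
Let $\Omega$ be the set of $z$ such that $\mathsf L_z$ is not supported on $\overline\mO$. The bimodules supported on $\overline\mO$ form a Serre subcategory of $\HC$. Its projective pro-objects are the $\varprojlim X/XI$, and they form the quotient $\widehat\cH/\Omega$ of $\widehat\cH$ by the $B_z$, $z\in\Omega$. Since $\dagger$ is exact on this subcategory, it is represented by a projective pro-object:
\[
F(X)=\Hom_{\widehat\cH/\Omega}(C,X),\qquad C=\bigoplus_xB_x\otimes(\mathsf L_x)_\dagger^*.
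\]
Only the cells attached to $\mO$ contribute to $C$.

Let $\Delta\in F(CC)=\Hom(C,CC)$ be the product of $\mathrm{id}_C\in F(C)$ with itself. By naturality, the product $F(X)\times F(Y)\to F(XY)$ is $(f,g)\mapsto(f\otimes g)\Delta$. Thus $C$ is a coalgebra with counit $1\in F(\one)$.

Write $C=\bigoplus_\cJ C_\cJ$. Distinct cells $\cJ,\cJ'$ attached to $\mO$ are incomparable, and all cells strictly above them lie in $\Omega$. Hence $C_\cJ C_{\cJ'}=0$, and $\Hom(C_\cJ,C_{\cJ'}C_{\cJ'})=0$ by Remark~\ref{whichideal}. So $C$ is a direct sum of coalgebras, and $\widehat\cW$ is a corresponding product of algebras. This gives the decomposition $\Fin_\la(e)=\bigoplus_\cJ\Fin_\cJ$.

We now fix $\cJ$ and let $C$, $F$ and $\widehat\cW$ denote the corresponding factors. By Remark~\ref{whichideal} we may compute in $\widehat\cH_\cJ$, so that $\delta$ and $\xi$ are defined as in Section~\ref{S2}. Put
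\[
A_0=\widehat\cW/\rad\widehat\cW,\qquad F_0(X)=\Hom^0(C,X)\quad(X\in\cA).
\]

\begin{lemma}\label{F0}
For $X\in\cA$, the head of the bimodule $F(X)$ is its quotient $F_0(X)$ by the morphisms of positive degree. The maps $f\otimes g\mapsto(f\bullet g)\delta$ make $F_0$ a monoidal functor from $\cA$ to $A_0$-bimodules.
\end{lemma}

\begin{proof}
The head of $B_x$ is $\mathsf L_x$, and $\Hom(C,B_x)\to\Hom(C,\mathsf L_x)$ has the morphisms of positive degree as its kernel. Since $\dagger$ preserves heads, the first claim follows.

The elements of degree greater than $a$ in $\widehat\cW=\Hom(C,\one)$ form a topologically nilpotent ideal. The map $F(\epsilon)$ identifies the quotient with the semisimple bimodule $F_0(D)$. So this ideal is the radical and $F_0(D)\cong A_0$, with $\xi$ corresponding to $1$.

The bimodule $T=F_0(X)\otimes_{A_0}F_0(Y)$ is a quotient of $F(X)\otimes F(Y)=F(XY)$. By Lemma~\ref{radical}, the map $F(X\bullet Y)\to T$ induced by $\iota$ is surjective. As $T$ is semisimple, we get a surjection $F_0(X\bullet Y)\to T$. Taking the component of degree $-a$ in $F(XY)$ defines a left inverse $T\to F_0(X\bullet Y)$, which sends $f\otimes g$ to $(f\bullet g)\delta$. So both maps are isomorphisms.
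\end{proof}

Thus $\cM=A_0\text{-mod}$ is a module category over $\cA$. Its objects are the semisimple objects of $\Fin_\cJ$. The lemma also shows that taking heads identifies $\cA$ monoidally with the category of semisimple Harish-Chandra bimodules used in \cite{LO}; compare \cite{BFO}.

\begin{theorem}\label{main}
There is an isomorphism $F(X)\cong\prod_i\Hom^i(C,X)$, natural in $X$, under which the products are $(f,g)\mapsto(f\otimes g)\iota\delta$. In particular
\[
\widehat\cW\cong\prod_{i\geq0}\mA_i,\qquad\text{where }\ \mA=F_0(\cR_\cJ),\quad\mA_i=\Hom^{a+i}(C,\one).
\]
\end{theorem}

\begin{proof}
We have $\Hom_\cA(C,X)=\Hom_\cM(A_0,X\bullet A_0)$. By Lemma~\ref{F0}, the coalgebra $(C,\delta)$ is therefore dual to the internal endomorphism algebra of the generator $A_0$ of $\cM$. By \cite{Os1}, its comodules in $\cA$ form the category $\cM$, and its bicomodules form the category of $\cA$-linear endofunctors of $\cM$. The latter is semisimple, \cite[Theorem 2.18]{ENO}. So the injective map of bicomodules $\delta$ has a retraction, and Proposition~\ref{rigid} applies.
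\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The category $\cA$ acts on $\cM$ by tensoring with the bimodules $F_0(X)$. A nilpotent $\cR_\cJ$-module in $\cM$ is therefore the same as a finite dimensional $\mA$-module killed by $\mA_i$ for large $i$. Now use Theorem~\ref{main}.
\end{proof}

Put $\mF(X)=\Hom^\bullet(C,X)$. These are finitely generated graded $\mA$-bimodules with completions $F(X)$. So they define an action of $\cH$ on graded $\mA$-modules, which preserves the category $\cP$ of finitely generated graded projective modules.

\begin{corollary}\label{singular}
Let $\mu$ be dominant with stabilizer $W_\mu$, and choose a regular dominant $\la$ with $\la-\mu$ in the root lattice. Let $B=\End_{R^{W_\mu}}(R)$, an algebra in $\cH$. Then $\Fin_\mu(e)$ is the category of finite dimensional nilpotent modules over the graded algebra $\prod_\cJ\Hom^\bullet(C_\cJ,B)$.
\end{corollary}

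\begin{proof}
The translation functors $T:\Fin_\la(e)\to\Fin_\mu(e)$ and $T'$ in the opposite direction are biadjoint, and $TT'$ is a sum of $|W_\mu|$ identity functors. So $T'$ is exact and faithful, and $\Fin_\mu(e)$ is the category of modules over the monad $T'T$. Under Soergel's functor, $T$ and $T'$ become restriction and induction for $R^{W_\mu}\subset R$, see \cite{So}, \cite{Vu}. Hence the monad is $B$, and its modules are the modules over $F(B)$. Apply Theorem~\ref{main}.
\end{proof}

\subsection{The principal block and endoscopy}
Let $\la=\rho$ and let $e$ be special. There is then exactly one cell $\cJ$ attached to $e$. Let $Y$ be the set of simple objects of $\Fin_\rho(e)$, and let $\Gamma$ be Lusztig's quotient of the component group of $e$. Let $\Spr(e)$ be the sum of those isotypic components of the top cohomology of the Springer fibre which belong to the family of $\cJ$. The regular orbit corresponds here to the trivial representation. The Weyl group acts on $\mC[Y]=K_0(\Fin_\rho(e))_\mC$ in such a way that $B_s$ acts by $1+s$.

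\begin{theorem}[{\cite[Theorem 1.1 and Section 7]{LO}, \cite{Os3}}]\label{LOthm}
If $\cJ$ is not exceptional, then $\Gamma$ acts faithfully on $Y$, and $\cA\simeq\Coh^\Gamma(Y\times Y)$ acts on $\cM=\Coh(Y)$ by convolution. Moreover $\mC[Y]\cong\Spr(e)$.

If $\cJ$ is exceptional and has $n$ left cells, then $\cA$ has a unique indecomposable module category. It has $2n$ simple objects.
\end{theorem}

In the exceptional case the component group has order two, so $|Y|\leq2n$ and $\cM$ is the unique indecomposable module category. In all other cases the indecomposable module categories over $\cA$ are the categories $\Coh^{H,\psi}(Y)$ of $\psi$-twisted $H$-equivariant sheaves, for $H\subset\Gamma$, \cite{Os2}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The pairs $(\mg,\la)$ and $(\mg',\rho)$ have the same category $\cH$, hence the same $\cA_\cJ$ and $\cR_\cJ$. Let $\cM'$ be the module category of $(\mg',e')$. If $\Gamma=1$ or $\cJ$ is exceptional, then $\cM_\cJ$ is a direct sum of copies of $\cM'$, and Theorem~\ref{thmA} gives the claim.

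Otherwise $\Gamma$ acts on $\cM'$ by $\cA_\cJ$-linear autoequivalences, and hence on the $\cR_\cJ$-modules in $\cM'$. The category $\cM_\cJ$ is a direct sum of twisted equivariantizations of $\cM'$. An $\cR_\cJ$-module in such an equivariantization is the same as a twisted equivariant $\cR_\cJ$-module in $\cM'$. Again Theorem~\ref{thmA} applies.
\end{proof}

\section{Polynomial modules}\label{S4}

Let $\la$ be regular and fix a cell $\cJ$ attached to $e$.

\begin{definition}
The category $\Fin_\cJ^\pol$ is the smallest full subcategory of $\Fin_\cJ$ which contains the simple modules and is closed under finite direct sums, subquotients and the action of $\cH$.
\end{definition}

By Lemma~\ref{F0}, the head of $X\cdot L$ is $X\bullet L$ for $X\in\cA$ and semisimple $L$. In particular the graded module $N=D\cdot A_0=\mF(D)\otimes_\mA A_0$ is generated by $\xi\otimes1$. Let $K\subset\mA$ be the annihilator of this generator, and put $f_z=\dim F_0(B_z)$.

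\begin{prop}\label{poly}
The left ideal $K$ is two-sided, and $\mK=\mA/K$ has the following properties.
\begin{enumerate}
\item $\Fin^\pol_\cJ$ is the category of finite dimensional $\mK$-modules.
\item For $X\in\cA$ and semisimple $L$, the projective cover of $X\bullet L$ in this category is $X\cdot L$.
\item The map $\mA\to A_0\otimes_\mA\mF(D)$, $g\mapsto1\otimes\xi g$, is surjective with kernel $K$. The algebra $\mK$ is Frobenius.
\item The graded dimension of $\mK$ is $v^a\sum_{d,d',z}f_zh_{d,d',z}$.
\end{enumerate}
Here $z$ runs through $\cJ$, and $d,d'$ run through its Duflo involutions.
\end{prop}

\begin{proof}
Let $w\in W_\la$. By adjunction and the description of heads,
\begin{equation}\label{count1}
\dim\Hom(N,B_w\cdot A_0)=\dim\Hom(B_{w^{-1}}D\cdot A_0,A_0)=\sum_{z,d}f_z\,h_{w^{-1},d,z}(1).
\end{equation}
Write $A_0=(U/I_0)_\dagger$. Since $A_0\cong F_0(D)$, the composition factors of $U/I_0$ from $\cJ$ are the $\mathsf L_d$, each occurring once. As $C=\bigoplus_zB_z^{\oplus f_z}$, we get
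\begin{equation}\label{count2}
\dim B_w\cdot A_0=\dim\Hom(B_{w^{-1}}C,U/I_0)=\sum_{z,d}f_z\,h_{w^{-1},z,d}(1).
\end{equation}
The two numbers agree. Indeed, by P15 the action $b_u*t_z=\sum_{y\in\cJ}h_{u,z,y}t_y$ commutes with right multiplication in the asymptotic ring, \cite[18.9, 18.10]{Lu2}. So $b_u*t_z=(b_u*\sum_dt_d)\,t_z$. Summing the coefficients of the Duflo involutions gives $\sum_dh_{u,z,d}=\sum_dh_{u,d,z^{-1}}$. Also $f_z=f_{z^{-1}}$, because $F_0$ preserves duals.

Now $\Hom(N,M)$ is the subspace of $M$ killed by $K$. Hence $K$ kills every $B_w\cdot A_0$. In particular it kills $N$, so it is two-sided and $N\cong\mK$. It also kills $X\cdot N=XD\cdot A_0$ for all $X\in\cH$. By exactness, the $\mK$-modules are closed under $\cH$. They include the simple modules, and they are quotients of sums of copies of the polynomial module $N$. This proves (1).

The modules $D\cdot L$ are summands of sums of copies of $N$, so they are projective over $\mK$. For any $\mK$-module $M$, the $\mK$-module $D\cdot M$ is filtered by such modules and is therefore projective. Since $X$ is a summand of $DX$, the module $X\cdot L$ is a summand of $D\cdot(X\cdot L)$. This proves (2).

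As $D$ is self-dual, $N\cong\Hom_\mA(\mF(D),A_0)$ is the linear dual of the right module $A_0\otimes_\mA\mF(D)$. The latter is thus killed by $K$ and has the dimension of $\mK$. It is generated by $1\otimes\xi$, by Lemma~\ref{F0}. This proves (3). The graded form of \eqref{count1} computes $\End^\bullet(N)=\mK^{\rm op}$ and gives (4).
\end{proof}

\begin{ex}
Let $e$ be regular and $\la=\rho$. Then $\cJ=\{w_0\}$ and $\mA=R$, while $\mK$ is the coinvariant algebra. So $\Fin_\rho(e)$ has no projective objects, but $\Fin^\pol_\rho(e)$ does.
\end{ex}

We also find out where Weyl's theorem on complete reducibility survives. For minimal orbits compare \cite{Pe}.

\begin{corollary}
Let $\mg$ be simple and $\la$ regular. Then $\Fin_\cJ$ is semisimple if and only if $\cJ=\{1\}$ and $W_\la$ has the same rank as $\mg$.
\end{corollary}

\begin{proof}
By Proposition~\ref{poly}(4), $\mK$ is nonzero in degree $2a$. So semisimplicity forces $a=0$, that is, $\cJ=\{1\}$. In this case Theorem~\ref{thmB} applies with $e'=0$. The category $\Fin_\rho(0)$ for $\mg'$ is semisimple exactly when $\mg'$ has no centre.
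\end{proof}

\section{The dual Springer fibre}\label{S5}

In this section $\mg$ is simple, $\la=\rho$, and $e$ is special with cell $\cJ$. A check indicates the corresponding object for $(\check\mg,\check e)$. The cell of $\check e$ is $w_0\cJ$, and the Springer fibre of $\check e$ has dimension $a=\mathbf a(\cJ)$.

\subsection{Springer representations and the sign character}

\begin{lemma}\label{sign}
If $\cJ$ is not exceptional, then $\Spr(\check e)\otimes\sgn\cong\Spr(e)$.
\end{lemma}

\begin{proof}
Tensoring with $\sgn$ exchanges the two families and their special members, \cite[Chapter 4]{Lu1}. This settles the case $\Gamma=1$.

For classical types we use the description of families and of the Springer correspondence by symbols, \cite[13.2, 13.3]{Ca}. The special symbol has entries $c_0\leq c_1\leq\cdots$, placed alternately in its two rows. Let $z_0<z_1<\cdots$ be the entries which occur once. There are $2k+1$ of them in types $\rm B,C$ and $2k+2$ in type $\rm D$, where $|\Gamma|=2^k$. The family is obtained by redistributing the $z_j$ between the rows.

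Two characters belong to the same orbit if and only if they give the same multiset after adding to the entry in position $q$ the number $\lfloor q/2\rfloor$ in types $\rm B,D$, or $\lceil q/2\rceil$ in type $\rm C$. The position of $z_j$ has the parity of $j$. Exchanging the rows of $z_j$ and $z_{j+1}$ swaps the entries in consecutive pairs of positions, from that of $z_j$ to that of $z_{j+1}$. So the multiset is preserved by the exchanges
\[
(z_0z_1),\ (z_2z_3),\ \ldots\quad\text{in types }{\rm B,D},\qquad (z_1z_2),\ (z_3z_4),\ \ldots\quad\text{in type }{\rm C}.
\]
They produce $2^k$ characters, which are therefore the constituents of $\Spr(e)$, each with multiplicity one. Tensoring with $\sgn$ reverses the order of the $z_j$. This interchanges the two sets of exchanges for $\rm B$ and $\rm C$, and preserves the set for $\rm D$.

For the remaining types we read the claim from the tables in \cite[13.3]{Ca}. In type $\rm E$, each dual pair with $\Gamma\neq1$ has constituents of the following dimensions, with matching multiplicities on the two sides:
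\[
\begin{array}{ll}
{\rm E}_6:&(30,15),\ (80,90,20);\\
{\rm E}_7:&(56,21),\ (120,105),\ (405,189),\ (420,336),\ (315,280,35);\\
{\rm E}_8:&(112,28),\ (210,160),\ (700,300),\ (2240,840),\ (2268,1296),\\
&(2800,2100),\ (4200,3360),\ (5600,2400),\ (1400,1008,56),\\
&(1400,1575,350),\ (4480,5670,4536,1680,1400,70).
\end{array}
\]
They correspond under $\sgn$; for instance the two characters of degree $15$ are $\phi_{15,5}$ and $\phi_{15,17}$. In types ${\rm F}_4$ and ${\rm G}_2$, the identification of the two Weyl groups exchanges long and short reflections. This exchange, composed with $\sgn$, takes $\phi'_{2,4}$ to $\phi'_{2,16}$. It fixes the constituents $\phi_{12,4},\phi'_{9,6},\phi''_{6,6},\phi'_{1,12}$ for ${\rm F}_4(a_3)$ and $\phi_{2,1},\phi'_{1,3}$ for ${\rm G}_2(a_1)$.
\end{proof}

\subsection{Extensions and convolution}
Let $\check U_\rho$ be the quotient of $U(\check\mg)$ at the trivial central character. Let $\cG$ be the generalized Gelfand--Graev $(\check U_\rho,\check\cW_\rho)$-bimodule. Skryabin's functor $S=\cG\otimes_{\check\cW_\rho}-$ is exact and preserves all Ext groups; see the appendix to \cite{Pr} and \cite[Section 6]{GG}. For a Harish-Chandra $\check U_\rho$-bimodule $V$ we have
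\begin{equation}\label{ginz}
V\otimes^{\mathbb L}_{\check U_\rho}\cG\cong S(V_\dagger)
\end{equation}
compatibly with the right action of $\check\cW_\rho$, by \cite[Section 4]{Gi} and \cite[Section 3.5]{Lo1}.

\begin{lemma}\label{serre}
There is an autoequivalence $\nu$ of the category of finite dimensional $\check\cW_\rho$-modules such that the Yoneda product gives perfect pairings
\[
\Ext^{2a-i}(M',\nu M)\times\Ext^i(M,M')\longrightarrow\Ext^{2a}(M,\nu M)\longrightarrow\mC.
\]
\end{lemma}

\begin{proof}
By the localization theorem $\check U_\rho$ has finite global dimension, and hence so does $\check\cW_\rho$. The associated graded of $\check\cW_\rho$ is the coordinate ring of the nilpotent part of the Slodowy slice, a complete intersection of dimension $2a$, \cite{Pr}. So for finite dimensional $M$, the groups $\Ext^i(M,\check\cW_\rho)$ vanish for $i\neq2a$, and $M^\vee=\Ext^{2a}(M,\check\cW_\rho)$ is finite dimensional. The functor $M\mapsto M^\vee$ is a duality between left and right modules, and $\mathrm{RHom}(M,-)\cong M^\vee\otimes^{\mathbb L}-[-2a]$. Taking linear duals gives the claim with $\nu M=(M^\vee)^*$.
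\end{proof}

Let $\mathcal B$ be the flag variety of $\check\mg$. The category $\cH$ is monoidally equivalent to the category of equivariant semisimple complexes on $\mathcal B\times\mathcal B$, with $B_y$ the intersection complex of the orbit labelled $y$, \cite{BY}. By localization and convolution of $D$-modules, $\cH$ acts on the bounded derived category of $\check U_\rho$-modules. We denote this action by juxtaposition.

The global sections of $B_y$ form a simple Harish-Chandra bimodule $\mathsf V_y$, and every simple one arises in this way. Its associated variety is the closure of the orbit of $\check e$ if $y\in\cJ$, and is strictly smaller if $y>\cJ$.

Let $\cE_0$ be the category of modules $S(M)$ with $M$ finite dimensional and semisimple. Let $\cE$ be the category of finite direct sums of their shifts. The graded morphism spaces in $\cE$ are the Ext groups over $\check\cW_\rho$.

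\begin{prop}\label{action}
The category $\cE$ is stable under $\cH$, and the action factors through $\cH_\cJ$. For $X\in\cA$ and $m\in\cE_0$ we have $Xm\cong\bigoplus_{j=-a}^am_j$ as in \eqref{dec}, with $m_j\in\cE_0$ and $m_a\cong m_{-a}$. The rule $X\bullet m=m_{-a}$ makes $\cE_0$ a module category over $\cA$.
\end{prop}

\begin{proof}
The functor $\Psi(X)=\mathrm R\Gamma(X)\otimes^{\mathbb L}_{\check U_\rho}\cG$ commutes with the left action of $\cH$, since this action involves only the first factor of $\mathcal B\times\mathcal B$. Restrict $\Psi$ to the ideal generated by the $B_y$ with $y\geq\cJ$. By \eqref{ginz}, $\Psi(B_y)=S((\mathsf V_y)_\dagger)$. This is zero for $y>\cJ$. For $y\in\cJ$ the bimodule $(\mathsf V_y)_\dagger$ is semisimple.

The right action of $\check\cW_\rho$ on $\cG$ therefore gives an action of $\check A_0$ on the functor $\Psi$. For a simple module $L$, a corresponding primitive idempotent of $\check A_0$ cuts out an $\cH$-linear summand $\Psi_L$ with
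\[
\Psi_L(B_y)=S\big((\mathsf V_y)_\dagger\otimes_{\check\cW_\rho}L\big)\in\cE_0.
\]
If $\mathsf V_y$ is the socle of the primitive quotient of $\check U_\rho$ attached to $L$, then $\Psi_L(B_y)=S(L)$. So $X\,S(L)=\Psi_L(XB_y)$ for all $X\in\cH$.

For $w\not\leq\cJ$ all summands of $B_wB_y$ lie strictly above $\cJ$, so $B_w$ acts by zero. The decomposition of $Xm$ follows from \eqref{dec}, and $m_a\cong m_{-a}$ follows from the hard Lefschetz isomorphism $\ell$. Both $(X\bullet X')\bullet m$ and $X\bullet(X'\bullet m)$ are the lowest summand of $XX'm$, which gives the associativity constraint. The unit constraint $(\epsilon\otimes1)\iota$ is invertible on $S(L)$ because it is invertible on $B_y$.
\end{proof}

\begin{prop}\label{match}
The module categories $\cE_0$ and $\cM$ over $\cA$ are equivalent.
\end{prop}

\begin{proof}
If $\cJ$ is exceptional, then $\cE_0$ is nonzero and has $|\check Y|\leq2n$ simple objects. So the claim follows from Theorem~\ref{LOthm}. Assume from now on that $\cJ$ is not exceptional.

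The split Grothendieck groups $[\cP]$ and $[\cE]$ are modules over the Hecke algebra. At $v=\pm1$ we identify this algebra with $\mC[W]$ by $vb_s=1+s$. At $v=1$, the module $[\cP]$ is dual to $\mC[Y]$, and hence isomorphic to $\Spr(e)$.

At $v=-1$, the module $[\cE]$ becomes the Grothendieck group $\mC[\check Y]$. On the Grothendieck group of Harish-Chandra bimodules, the wall-crossing functor acts by $1+s$ and convolution with $B_s$ acts by $s-1$; both are seen on principal series. Applying $V\mapsto V_\dagger\otimes L$, we get the same formulas on $\mC[\check Y]$. So this specialization of $[\cE]$ is $\Spr(\check e)\otimes\sgn$. Outside the exceptional families, the characters of the Hecke algebra on the standard basis are polynomials in $v^2$, \cite[Chapter 3]{Lu1}. Hence the specialization at $v=1$ is the same.

By Lemma~\ref{sign}, $[\cP]$ and $[\cE]$ have the same character. For $x\in\cJ$, the coefficient of $v^{-a}$ in the trace of $b_x$ is the trace of $t_x$ on $K_0(\cM)$ and on $K_0(\cE_0)$ respectively. The complexified asymptotic ring is semisimple, so $K_0(\cE_0)_\mC\cong\mC[Y]$ as modules over it.

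Write $\cE_0=\bigoplus_i\Coh^{H_i,\psi_i}(Y)$. The regular representation of $\Gamma$, placed on the diagonal of $Y\times Y$, is an object of $\cA$. It acts on $\mC[Y]$, and hence on $K_0(\cE_0)_\mC$, by the scalar $|\Gamma|$. On the other hand, the class of its product with a sheaf in $\Coh^{H_i,\psi_i}(Y)$ depends only on the dimensions of the stalks of that sheaf. So taking dimensions of stalks is injective on each summand of $K_0(\cE_0)_\mC$, and we obtain
\[
\mC[Y]\cong\bigoplus_i\mC[Y]^{H_i}
\]
as modules over $\End_\Gamma(\mC[Y])$. The simple module $\mC[Y]^\Gamma$ occurs once on the left and once in each summand on the right. So there is only one summand, and its group $H$ acts trivially on $Y$. Thus $H=1$ and $\cE_0\simeq\Coh(Y)=\cM$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Let $m\in\cE_0$ correspond to $A_0\in\cM$, and put $E=\Ext^\bullet(m,m)$. Every simple object of $\cE_0$ is a summand of $m$. It suffices to prove $\mK^{\rm op}\cong E$ and then pass to basic algebras.

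\emph{Step 1: a morphism of $2$-representations.} The identity of $C$ corresponds to a coaction of $(C,\delta)$ on $A_0$, and hence on $m$. Composing with $\iota$ gives a coaction $c:m\to Cm$ of the coalgebra $(C,\iota\delta)$, of degree $-a$. Define
\[
\Phi_X:\mF(X)\longrightarrow\Hom^\bullet(m,Xm),\qquad f\longmapsto(f\otimes1)c.
\]
Coassociativity gives $\Phi_{XX'}(fg)=(1_X\otimes\Phi_{X'}(g))\,\Phi_X(f)$. In particular $\Phi_\one:\mA^{\rm op}\to E$ is a homomorphism of graded algebras, and it is bijective in degree $0$.

It defines a functor $\Phi:\cP\to\cE$ with $\Phi(\mA)=m$. The maps $\Phi_X$ give natural morphisms $\Phi(X\cdot\mA)\to Xm$, compatible with products and with the unit. Since $\cH$ is rigid, these morphisms are invertible, \cite[Lemma 2.10]{DSS}. So $\Phi$ commutes with the action of $\cH$.

\emph{Step 2: comparing heads.} In both $\cP$ and $\cE$, the radical consists of the morphisms whose components between unshifted indecomposable objects have positive degree. As $\Phi$ is bijective on indecomposable objects and on morphisms of degree $0$ between them, it induces an isomorphism
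\[
A_0\otimes_\mA\mF(D)=\Hom^\bullet(\mA,D\cdot\mA)/\rad\;\xrightarrow{\ \sim\ }\;\Hom^\bullet(m,Dm)/\rad=:V.
\]
Define $\beta:E\to V$ by $\beta(f)=(1_D\otimes f)\,\Phi_D(\xi)$. Then $\beta\Phi_\one$ is the map $g\mapsto1\otimes\xi g$. By Proposition~\ref{poly}(3) it is surjective with kernel $K$. It remains to show that $\beta$ is injective, for then $\Phi_\one$ is surjective with kernel $K$.

\emph{Step 3: injectivity.} The map $\beta$ is surjective of degree $-a$. The highest summand of $Dm$ is isomorphic to $D\bullet m=m$, so $\dim V_a=\dim E_0$. Let $n_L$ be the multiplicity of the simple module $L$ in $m$. By Lemma~\ref{serre},
\[
\dim E_{2a}=\dim\Hom(m,\nu m)=\sum_Ln_Ln_{\nu L}\leq\sum_Ln_L^2=\dim V_a.
\]
So $\beta$ is injective on $E_{2a}$. The kernel of $\beta$ is graded and closed under left composition with $E$. By Lemma~\ref{serre}, for every nonzero homogeneous $f\in E$ there is $g\in E$ with $0\neq gf\in E_{2a}$. Hence the kernel is zero. \qed

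\begin{corollary}
Suppose that $\Gamma=1$, and fix a left cell in $\cJ$ with Duflo involution $d$. The finite dimensional simple $\check\cW_\rho$-modules can be labelled by this left cell in such a way that
\[
\sum_i\dim\Ext^i_{\check\cW_\rho}(\check L_x,\check L_y)\,v^i=v^ah_{y^{-1},x,d}.
\]
\end{corollary}

\begin{proof}
Let $L$ be the simple $\cW$-module with $B_d\bullet L=L$. As $x$ runs through the left cell, the $B_x\bullet L$ are the simple modules and the $B_x\cdot L$ are their projective covers in $\Fin^\pol_\rho(e)$. We have
\[
\Hom^\bullet(B_x\cdot L,B_y\cdot L)=\Hom^\bullet(B_{y^{-1}}B_x\cdot L,L).
\]
Only the summands $B_d$ contribute, each with a line in degree $a$. Apply Theorem~\ref{thmC}.
\end{proof}

\section{Connections with category $\cO$ and arc algebras}\label{S6}

Let $\mathfrak p$ be a parabolic subalgebra with Richardson element $e$, and assume that the component group of $e$ is trivial. Let $I$ be the annihilator of the parabolic Verma module of highest weight $0$. It is a primitive ideal with associated variety $\overline\mO$.

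The Bernstein--Gelfand equivalence \cite{BG} sends $U/I$ to this module. It identifies $\cO_0^{\mathfrak p}$ with the category of $V\in\HC$ such that $VI=0$, because both categories consist of the quotients of the translates of these two objects. The algebra $(U/I)_\dagger$ is simple, with simple module $L$. So we have an exact functor
\[
\mathbb V:\cO_0^{\mathfrak p}\longrightarrow\Fin_\rho(e),\qquad V\longmapsto V_\dagger\otimes_\cW L.
\]
Functors of this kind appear in \cite{BK} and \cite{Lo2}. Since $\mathbb V(X/XI)=X\cdot L$, its values are polynomial.

\begin{proof}[Proof of Theorem~\ref{thmD}]
The simple objects not killed by $\mathbb V$ are those of maximal Gelfand--Kirillov dimension. They are the $\mathsf L_x$ with right annihilator $I$. By Theorem~\ref{LOthm} they correspond to the points of $Y\times\{L\}$, so $\mathsf L_x\mapsto\mathbb V(\mathsf L_x)=B_x\bullet L$ is a bijection onto $Y$. The projective cover $B_x/B_xI$ of $\mathsf L_x$ goes to $B_x\cdot L$. By Proposition~\ref{poly}, this is the projective cover of $B_x\bullet L$ in $\Fin_\rho^\pol(e)$.

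Thus $\mathbb V$ induces an exact faithful functor from $\cO_0^{\mathfrak p}/\ker\mathbb V$ to $\Fin^\pol_\rho(e)$, which is bijective on simple objects and preserves projective covers. Dimensions of morphism spaces between indecomposable projectives are composition multiplicities, so they are preserved. Hence the induced functor is an equivalence.

By Irving's theorem \cite{Ir}, the projective covers of these $\mathsf L_x$ are exactly the indecomposable projective-injective objects of $\cO_0^{\mathfrak p}$. If $P_{\rm inj}$ is their direct sum, then
\[
\End_\mg(P_{\rm inj})\cong\End_\cW(P).
\]
The functor $\mathbb V$ is fully faithful on projectives by the double centralizer property \cite[Theorem 10.1]{St}.

Now let $\mg=\mathfrak{so}_{2k}$ and let $\mathfrak p$ have type ${\rm A}_{k-1}$. The Richardson element has Jordan type $2^k$ for even $k$ and $(2^{k-1},1^2)$ for odd $k$. Its centralizer in $SO(2k)$ is connected. For even $k$ the two choices of $\mathfrak p$ give the two orbits of type $2^k$. By \cite{ES2}, the algebras $\End_\mg(P_{\rm inj})$ for the two choices are $\mK_k^{\rm even}$ and $\mK_k^{\rm odd}$. This proves the last assertion.
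\end{proof}

In the last case $\check e$ has Jordan type $(k,k)$, and Theorem~\ref{thmC} identifies the arc algebra a second time.

\begin{corollary}
Let $k\geq4$. The algebra $\mK_k^{\rm even}$ is isomorphic to the Ext algebra of the finite dimensional simple modules over the $W$-algebra of $\mathfrak{so}_{2k}$ of Jordan type $(k,k)$ at the trivial central character.
\end{corollary}

\end{document}
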